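\documentclass[parskip=half,bibliography=totoc]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}
\usepackage[T1]{fontenc}
\usepackage[top=1in,bottom=1in,left=1.25in,right=1.25in]{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\renewcommand{\d}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Alt}{Alt}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{mydef}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newenvironment{numberedlist}{\begin{enumerate}[\upshape(i)]}{\end{enumerate}}

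\title{Compact quaternionic K\"ahler cone-manifolds of negative scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct compact four-dimensional quaternionic K\"ahler cone-manifolds of negative scalar curvature which are not locally symmetric. They form a one-parameter family on the topological four-sphere, have cone angles at most $\pi$ and bounded curvature, and admit no non-zero local Killing field. We obtain them from a hyper-K\"ahler K3 orbifold whose complex structures are rotated by the icosahedral group, by varying one cone angle of the quotient. The scalar curvature changes sign as this angle passes through its orbifold value.\par
\emph{Keywords: quaternionic K\"ahler manifolds, anti-self-dual Einstein metrics, cone-manifolds, K3 orbifolds, rotating symmetries}\par
\emph{MSC classification: 53C26, 53C25.}
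\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is the existence problem for compact quaternionic K\"ahler spaces which are not locally symmetric. In dimension four, where we shall work, a quaternionic K\"ahler metric is by definition an anti-self-dual Einstein metric of non-zero scalar curvature. Compact quaternionic K\"ahler manifolds of positive scalar curvature are symmetric in this dimension \cite{Hit81}, and proofs of the corresponding statement in all dimensions, the LeBrun--Salamon conjecture, have recently been announced \cite{Ope26,HLW26}. For negative scalar curvature the problem is open. Complete examples exist in infinite-dimensional families \cite{LeB91}, but all known compact examples, and even all known complete examples of finite volume, are locally symmetric. The negatively curved Einstein four-manifolds of Fine and Premoselli \cite{FP20}, for instance, are not anti-self-dual.

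A rich source of inhomogeneous metrics is the HK/QK correspondence \cite{Hay08}, which starts from a hyper-K\"ahler manifold with a circle action rotating the complex structures. Cort\'es, Saha and Thung \cite{CST} determined the curvature of the resulting metrics, and used its norm to show that a series of complete examples is not locally homogeneous. Metrics of this kind have quotients with one end of finite volume \cite{CRT,Cor}. The correspondence cannot give a compact manifold of negative scalar curvature directly, because its output carries a Killing field, which Bochner's theorem forbids.

It is natural to admit orbifold or cone singularities. By a cone-manifold we mean a compact length space which is a Riemannian manifold outside a complex of codimension two, and whose metric is asymptotic to a flat polyhedral cone at each point of that complex. For positive scalar curvature this leads to many non-symmetric examples, found with the help of continuous symmetries \cite{GL88,Hit96,AL13}. For negative scalar curvature there are real and complex hyperbolic cone-manifolds \cite{MR18,Thu98}. To our knowledge, however, no example which fails to be locally symmetric was known in this larger class either.

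We construct such examples. \emph{For every $\vartheta$ slightly smaller than $2\pi/5$, the four-sphere carries a quaternionic K\"ahler cone metric of negative scalar curvature, with cone angles $\pi$, $2\pi/3$ and $\vartheta$, which has bounded curvature and no non-zero local Killing field} (Theorem~\ref{thm:final}). Thus compactness does not force a negative quaternionic K\"ahler metric to be locally symmetric, or even to arise locally from the HK/QK correspondence, once cone angles at most $\pi$ are allowed. Since $\vartheta$ is not of the form $2\pi/n$, these spaces are not orbifolds. We do not settle the problem for manifolds or orbifolds, nor in higher dimensions.

Like the HK/QK correspondence, our construction starts from a hyper-K\"ahler space with a rotating symmetry, but the circle is replaced by the icosahedral group. On the quotient, the bundle $\Lambda^+$ is flat with irreducible holonomy, and this removes the obstructions to solving the linearized equations. By Chern--Weil theory, no smooth deformation can give a quaternionic K\"ahler metric. We show that a change of cone angle does.

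Several ingredients come from earlier work. We use the description of anti-self-dual Einstein metrics by $SO(3)$-connections due to Pleba\'nski and Capovilla, Jacobson and Dell \cite{Ple77,CJD90}, whose elliptic theory was developed by Fine \cite{Fin11}. In the hyper-K\"ahler limit it becomes Donaldson's equation for triples of two-forms \cite{Don06}. Finite isometry groups of K3 surfaces preserving no complex structure appear in \cite{Hit74,FL21}. The idea of producing curvature of either sign by varying a cone angle is modeled on the regeneration of hyperbolic and spherical structures from Euclidean ones in dimension three \cite{Por98}. For Einstein metrics, variations of the cone angle were studied infinitesimally at hyperbolic cone-manifolds in \cite{Mon06}, and have recently been used to construct metrics of positive scalar curvature \cite{Ozu26}.

In Section~\ref{sec:background}, we construct the K3 orbifold and a family of model cone metrics on its quotient. Section~\ref{sec:main} contains the main theorems. We first show that the Levi-Civita connections of the model metrics form a smooth family of operators between fixed Sobolev spaces, although their coefficients are singular. This is where rotations of order five are needed, and it replaces all analysis on cones by ordinary elliptic theory on an orbifold. The existence theorem then follows from a residue computation and the implicit function theorem. In Section~\ref{sec:applications}, we determine the curvature behavior, the local symmetries and the topology of the examples.

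\section{Icosahedral symmetry and cone metrics}
\label{sec:background}

Tensor fields and Sobolev spaces on an orbifold are understood in the usual way, as invariant objects in uniformizing charts. We use Hodge theory and elliptic $L^p$-theory on compact orbifolds without further comment, and write $\norm{\cdot}_{m,p}$ for the norm of $W^{m,p}$.

\subsection{Quaternionic K\"ahler four-manifolds from connections}

Let $g$ be a metric on an oriented four-manifold. A triple of two-forms is called standard for $g$ if it equals
\begin{equation*}
 (e^{12}+e^{34},\ e^{13}+e^{42},\ e^{14}+e^{23})
\end{equation*}
for some positive orthonormal coframe. We declare the standard triples to be the positive orthonormal frames of $\Lambda^+$.

Let $E$ be an oriented Euclidean bundle of rank three, identified with $\mathfrak{so}(E)$ by the cross product. An $E$-valued two-form $\omega$ is \emph{adapted} to $g$ if its components $\omega^a$ in a positive orthonormal frame form a standard triple. In that case
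\begin{equation}\label{eq:Q}
 Q(\omega)\coloneqq\Big(\omega^a\wedge\omega^b-\tfrac13\delta^{ab}\sum_c\omega^c\wedge\omega^c\Big)_{a,b}=0.
\end{equation}
Conversely, near a standard triple the five equations \eqref{eq:Q} cut out a submanifold of dimension $13$. This is also the dimension of the orbit $GL^+(4,\R)/SU(2)$ of the triple. Hence every solution of \eqref{eq:Q} close to an adapted form is adapted to a unique metric, which is a smooth pointwise function of the form.

\begin{prop}[\cite{Ple77,CJD90,Fin11}]\label{prop:connection}
Let $p>4$, let $\omega\in W^{2,p}_{\mathrm{loc}}$ be adapted to $g$, and let $A$ be a metric connection on $E$ of class $W^{2,p}_{\mathrm{loc}}$ with curvature $F_A=\kappa\omega$ for a constant $\kappa\neq0$. Then $g$ is anti-self-dual and Einstein, with $\scal=-12\kappa$. It is real-analytic in harmonic coordinates.
\end{prop}
\begin{proof}
We recall the argument in order to check the regularity. The Bianchi identity gives $\d_A\omega=0$. This is a linear algebraic equation for $A$ in terms of the one-jet of $\omega$. Its unique solution is the Levi-Civita connection of $\Lambda^+$, transferred to $E$ by $\omega$ \cite[Section~2.1]{Fin11}. The anti-self-dual part of the curvature of that connection is the trace-free Ricci tensor, and in our conventions its self-dual part is $-(W^++\scal/12)$. Thus the equations hold almost everywhere. Harmonic coordinates for $g$ are of class $W^{3,p}$, and in them the Einstein equation is elliptic and $g$ is analytic \cite{DK81}.
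\end{proof}

\subsection{A K3 orbifold with rotating icosahedral symmetry}

We need two standard facts about the K3 lattice $\Lambda=U^3\oplus E_8(-1)^2$.
\begin{enumerate}[(K1)]
\item Let $v_1,v_2,v_3\in\Lambda\otimes\R$ be orthogonal, with equal positive squares. There is a marked K3 surface $\tilde X$ on which the simple roots of the root system orthogonal to the $v_a$ are classes of smooth rational curves, such that the orbifold $X$ obtained by contracting these curves is hyper-K\"ahler, with K\"ahler class $v_1$ and holomorphic symplectic class $v_2+iv_3$. A Ricci-flat K\"ahler orbifold metric is unique in its class \cite{KT87}.
\item A Hodge isometry between the second cohomology lattices of two K3 surfaces which maps some K\"ahler class to a K\"ahler class is induced by a unique biholomorphism \cite[Chapter~VIII]{BHPV}.
\end{enumerate}
Throughout, $G$ is the alternating group on five letters.

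\begin{prop}\label{prop:K3}
There is a compact, non-flat hyper-K\"ahler four-orbifold $(X,g_0)$, obtained from a K3 surface by contracting two $E_8$-configurations, with an isometric action of $G$ such that:
\begin{numberedlist}
\item $G$ fixes both singular points;
\item $H^2(X,\R)=P\oplus P'$ is the sum of the two inequivalent three-dimensional irreducible representations of $G$, where $P$ is spanned by the K\"ahler forms.
\end{numberedlist}
\end{prop}
\begin{proof}
The group $G$ permutes the coordinates of $L=\{x\in\Z^5\mid\sum x_i=0\}$ and preserves the wedge pairing on $\bigwedge^2L\cong U^3$. On elements of order $1,2,3,5$, the character of $\bigwedge^2L$ takes the values $6,-2,0,1$. Its self-dual and anti-self-dual parts $P,P'$ are therefore the two three-dimensional irreducible representations. Since the character of $P'$ is irrational, $P'$ contains no non-zero rational vector. So the vectors of $\Lambda=\bigwedge^2L\oplus E_8(-1)^2$ orthogonal to $P$ form exactly $E_8(-1)^2$.

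Applying (K1) to an orthonormal basis of $P$, we obtain $(X,g_0)$ with K\"ahler forms $\omega^a$ and two $E_8$-singularities. Their links are integral homology spheres, so $H^2(X,\Z)=\bigwedge^2L$. The orbifold Euler characteristic is $6+\frac{2}{120}\neq0$, so $g_0$ is not flat.

Let $\tau\in G$. It rotates $(\omega^a)$ into another hyper-K\"ahler triple $(\omega'^a)$ for $g_0$. Let $X'$ be $X$ with the complex structure belonging to $\omega'^1$. Its minimal resolution $\tilde X'$ has trivial canonical bundle and $b_1=0$, so it is a K3 surface, and $H^2(\tilde X',\Z)=H^2(X,\Z)\oplus E_8(-1)^2$. Define an isometry $H^2(\tilde X,\Z)\to H^2(\tilde X',\Z)$ by $\tau$ on the first summand, and by matching the exceptional curves over each singular point. The matching is unique, as the $E_8$-diagram has no symmetries. This is a Hodge isometry. If $u\in E_8(-1)^2$ has intersection number one with every exceptional curve, it maps $v_1+\delta u$ to $\tau v_1+\delta u$, and both classes are K\"ahler for small $\delta>0$.

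By (K2), it is induced by a biholomorphism, which descends to $f_\tau:X'\to X$. By uniqueness of Ricci-flat metrics, $f_\tau$ is an isometry of $g_0$. It fixes both singular points and induces $\tau$ on $H^2(X,\Z)$. The uniqueness in (K2) shows that these properties characterize $f_\tau$, so $\tau\mapsto f_\tau^{-1}$ is an action.
\end{proof}

We set $M\coloneqq X/G$ and denote the induced orbifold metric again by $g_0$. By a \emph{plane rotation} we mean an element of $SO(4)$ fixing a two-plane pointwise. Let $S\subset M$ be the set of points whose local group contains a plane rotation of order five. This is the set along which we will change the cone angle.

For $d=2,3,4$, let $W_d\subset O(d)$ be the Coxeter group $[5]$, $[5,3]$, $[5,3,3]$, and let $\Gamma_d=W_d\cap SO(d)$. These are the rotation groups of the pentagon, the icosahedron and the $600$-cell. We let them act on the second factor of $\R^{4-d}\times\R^d$.

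\begin{lem}\label{lem:types}
The set $S$ contains the images of both singular points of $X$, where the local group is $\Gamma_4$. At any other point of $S$, the local group either equals $\Gamma_3$ or contains $\Gamma_2$ with index at most two.
\end{lem}
\begin{proof}
Write $SO(4)=Sp(1)_+\cdot Sp(1)_-$, with $Sp(1)_-$ acting trivially on $\Lambda^+$. At a singular point, the local group of $X$ is the binary icosahedral group $2I\subset Sp(1)_-$, whose normalizer in $SO(4)$ is $Sp(1)_+\cdot 2I$. The local group of $M$ lies in this normalizer, contains $2I$ and induces $G$ on $\Lambda^+$. It is therefore $2I\cdot2I=\Gamma_4$.

At a smooth point of $X$, a stabilizer of order divisible by five is cyclic of order five, dihedral of order ten, or all of $G$. In the irreducible four-dimensional representation of $G$, elements of order five fix no vector. So if the stabilizer is $G$ and contains a plane rotation of order five, the tangent representation is $\R\oplus\R^3$.
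\end{proof}

We speak accordingly of points of \emph{type} $4$, $3$ and $2$. The points of type $d$ form a stratum of codimension $d$, and in a linearizing chart $S$ is a finite union of two-planes.

\subsection{Model cone metrics}

From now on, $\eps$ is a small real parameter and $\lambda=1+\eps$. Let $\Delta^d_\eps\subset S^{d-1}$ be the spherical simplex obtained from a chamber of $W_d$ by replacing the dihedral angle $\pi/5$ by $\lambda\pi/5$ and keeping the others. It exists because its Gram matrix remains positive-definite; for $d=2$ it is an arc of length $\lambda\pi/5$. Gluing Euclidean cones over $\Delta^d_\eps$ in the pattern of the chambers of $W_d$ gives a flat polyhedral cone $C^d_\eps$.

Let $Z_d\subset S^{d-1}$ be the set of points whose stabilizer in $W_d$ has order divisible by five. On $\R^{4-d}\times\R^d$ we use coordinates $(y,z)$ and put $\rho=\abs z$. For $d=2$, the angular coordinate of $z$ is $\theta$. We will use the following two forms of metric:
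\begin{align}
 k_\eps&=q_\eps+\d\rho^2+\lambda^2\rho^2(\d\theta+\alpha)^2 &&(d=2),\label{eq:model2}\\
 k_\eps&=\d y^2+\d\rho^2+\rho^2h^d_\eps &&(d=3,4).\label{eq:model34}
\end{align}
Here $q_\eps$ is a smooth family of metrics and $\alpha$ is a one-form, both in the $y$-variables, and $h^d_\eps$ is provided by the next lemma.

\begin{lem}\label{lem:links}
For $d=3,4$ there is a smooth family of $W_d$-invariant metrics $h^d_\eps$ of constant curvature one on $S^{d-1}\setminus Z_d$, with $h^d_0$ the round metric, such that the cone over $h^d_\eps$ completes to $C^d_\eps$. Near each point with $z\neq0$ and $z/\rho\in Z_d$, the family \eqref{eq:model34} takes the form \eqref{eq:model2} or \eqref{eq:model34} with a smaller value of $d$, in coordinates independent of $\eps$.
\end{lem}
\begin{proof}
We construct diffeomorphisms $f^d_\eps$ from $\Delta^d_0\setminus Z_d$ to the corresponding part of $\Delta^d_\eps$, with $f^d_0=\mathrm{id}$, which extend smoothly across the walls and intertwine the reflections in corresponding walls. The pullback of the round metric then extends by reflection to $h^d_\eps$.

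Near $Z_d$ we give formulas. For $d=3$, the set $Z_3\cap\Delta^3_0$ is a vertex, and in polar coordinates about it we use $(\phi,\theta)\mapsto(\phi,\lambda\theta)$. For $d=4$, it is an edge, joining a vertex with stabilizer $W_3$ to one with stabilizer $W_2\times\Z_2$. Near the first vertex we use $(\phi,\xi)\mapsto(\phi,f^3_\eps(\xi))$ in polar coordinates. Near the rest of the edge we use $(t,\phi,\theta)\mapsto(\psi_\eps(t),\phi,\lambda\theta)$ in Fermi coordinates, where $\psi_\eps$ is a diffeomorphism between the edges with slope one near both ends and $\psi_0=\mathrm{id}$. The two formulas agree near the edge where both are defined.

For $x\in\Delta^d_0\setminus Z_d$, the angles between the walls through $x$ do not depend on $\eps$. Hence there is a smooth family of orthogonal maps, starting at the identity, which carries these walls to the corresponding walls of $\Delta^d_\eps$. We use it near $x$. Now we patch the local maps, viewed as $\R^d$-valued, by a $W_d$-invariant partition of unity and normalize. This preserves the intertwining property. The result is given by the formulas near $Z_d$ and is $C^1$-close to the identity elsewhere, so it is a diffeomorphism for small $\eps$.

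Near $Z_d$, the metrics obtained are
\begin{equation*}
 \d\phi^2+\lambda^2\sin^2\!\phi\,\d\theta^2,\qquad
 \d\phi^2+\sin^2\!\phi\,h^3_\eps,\qquad
 \d\phi^2+\lambda^2\sin^2\!\phi\,\d\theta^2+\cos^2\!\phi\,\psi_\eps'(t)^2\d t^2 .
\end{equation*}
Using $\rho\cos\phi$ and $\rho\sin\phi$ as coordinates on their cones proves the last assertion.
\end{proof}

\begin{lem}\label{lem:models}
There is a smooth family of orbifold metrics $k_\eps$ on $M\setminus S$ such that every point of type $d$ has a uniformizing chart in which $\Gamma_d$ acts linearly on $z$ and $k_\eps$ is given by \eqref{eq:model2} or \eqref{eq:model34}. In particular, $k_0$ is a smooth orbifold metric on $M$.
\end{lem}
\begin{proof}
Near the two points of type $4$, define $k_\eps$ by \eqref{eq:model34} in linearizing charts. We continue with $d=3$ and then $d=2$. Suppose that $k_\eps$ is defined near the points of type greater than $d$. After shrinking its domain, extend $k_0$ to an auxiliary metric on $M$, and use the normal exponential map of that metric along the stratum of type $d$.

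For $d=3$, define $k_\eps$ by \eqref{eq:model34}, with $y$ the arclength. The equivariant orthonormal frames of the normal bundle are unique up to the normalizer $W_3$ of $\Gamma_3$, which preserves $h^3_\eps$, so this is well-defined. For $d=2$, use \eqref{eq:model2}, where $\alpha$ is the normal connection and $q_\eps$ is any invariant extension of the metrics already given near the ends of the stratum.

In both model forms, $(y,z)$ are Fermi coordinates for $k_0$, and in \eqref{eq:model2} the form $\alpha$ is the normal connection. By Lemma~\ref{lem:links}, the new definition therefore agrees with the old one on a sufficiently thin tube. This defines $k_\eps$ near $S$, and we extend it to $M$ with a cutoff function.
\end{proof}

We call the charts of Lemma~\ref{lem:models} \emph{model charts}.

\subsection{Notation and a lemma on invariants}

To compare different cone angles, we transfer all tensors to the fixed metric $k_0$. Let $\Phi_\eps$ be the positive, $k_0$-self-adjoint endomorphism field on $M\setminus S$ with $k_\eps=k_0(\Phi_\eps\cdot,\Phi_\eps\cdot)$. It is discontinuous along $S$. However, $\Phi_\eps^{\pm1}$ and their $\eps$-derivatives are bounded. This is clear for \eqref{eq:model2}, and follows for \eqref{eq:model34} from scale invariance and induction on $d$.

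A representation $V$ of $SO(4)$ defines a bundle for $k_0$, again denoted by $V$, and one for $k_\eps$. The isometry $\Phi_\eps$ identifies the two. We write $u^\eps$ for the section of the second bundle corresponding to a section $u$ of the first.

\begin{mydef}
On $M\setminus S$, define the operator $D_\eps$ and the tensor field $R_\eps$ by
\begin{equation*}
 (D_\eps u)^\eps=\nabla^{k_\eps}(u^\eps),\qquad (R_\eps)^\eps=\mathrm{Riem}(k_\eps).
\end{equation*}
The \emph{weight} of $V$ is the largest frequency $n$ for which $e^{in\theta}$ occurs in the restriction of $V\otimes\mathbb C$ to a circle of plane rotations through the angle $\theta$.
\end{mydef}

The representations $\R^4$, $\Lambda^\pm$ and $\bigwedge^*\R^4$ have weight one, and weights add under tensor products.

\begin{lem}\label{lem:invariants}
In a representation of weight at most four, every $\Gamma_d$-invariant vector is $SO(d)$-invariant.
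\end{lem}
\begin{proof}
By the bound on the weight, a vector fixed by a plane rotation of order five is fixed by the whole circle of rotations about that plane. The Lie algebra of its stabilizer in $SO(d)$ is thus a $\Gamma_d$-invariant subspace containing a non-zero decomposable two-form. For $d=2,3$, the representation $\mathfrak{so}(d)$ of $\Gamma_d$ is irreducible. For $d=4$, it is the sum of the inequivalent irreducible representations $\Lambda^\pm$, neither of which contains such a form. In each case the subspace is all of $\mathfrak{so}(d)$.
\end{proof}

\section{Main theorems}
\label{sec:main}

The coefficients of $D_\eps-D_0$ blow up like the inverse distance to $S$. Our first task is to show that the local groups compensate for this. We can then solve the equation of Proposition~\ref{prop:connection} on a fixed Banach space.

\subsection{The Levi-Civita connection under a change of cone angle}

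\begin{thm}\label{thm:operators}
\leavevmode
\begin{numberedlist}
\item $R_\eps$ extends to a smooth family of smooth tensor fields on $M$.
\item Let $V$ have weight $w$, let $1\le m\le5-w$ and let $1<p<\infty$. Then
\begin{equation*}
 D_\eps:W^{m,p}(M,V)\to W^{m-1,p}(M,T^*M\otimes V)
\end{equation*}
is bounded, and depends smoothly on $\eps$ in the operator norm.
\end{numberedlist}
\end{thm}

The proof is local. In a model chart we trivialize $V$ by an $SO(d)$-equivariant, $k_0$-orthonormal frame. For $d\geq3$ this is the coordinate frame. For $d=2$ it consists of $\partial_{z_1},\partial_{z_2}$ and the horizontal lift of a $q_0$-orthonormal frame. Let $\Pi$ denote averaging of sections over $SO(d)$; it is bounded on $W^{m,p}$. We treat its image and its kernel in two separate lemmata.

\begin{lem}\label{lem:average}
On $SO(d)$-invariant sections in a model chart, $D_\eps$ coincides with a first-order operator whose coefficients are smooth in $(\eps,y,z)$, also across $S$. The tensor $R_\eps$ is smooth in the same sense.
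\end{lem}
\begin{proof}
Let $d\geq3$. Then $k_\eps$ is flat, so $R_\eps=0$. Near a point outside $S$, choose an orientation-preserving isometry $f$ from $k_\eps$ to the Euclidean metric which preserves $y$ and $\rho$. At each point $x$, the orthogonal map $r_x=\d f_x\circ\Phi_\eps^{-1}$ fixes the $y$-directions and sends the radial vector at $x$ to the one at $f(x)$. Hence $r_x\in SO(d)$ and $r_xx=f(x)$. For invariant $u$ this gives $u(f(x))=r_xu(x)$, that is, $u^\eps=f^*u$. Since $D_0u$ is invariant as well,
\begin{equation*}
 \nabla^{k_\eps}u^\eps=f^*(D_0u)=(D_0u)^\eps .
\end{equation*}
Thus $D_\eps u=D_0u$.

For $d=2$, the map $f:\theta\mapsto\lambda\theta$ is a local isometry from $k_\eps$ to
\begin{equation}\label{eq:smoothmodel}
 k'_\eps=q_\eps+\d\rho^2+\rho^2(\d\theta+\lambda\alpha)^2,
\end{equation}
which is smooth across $\rho=0$. Let $\Psi_\eps$ be the bundle isometry from $k'_\eps$ to $k_0$ which is the identity on the $z$-directions, and maps horizontal lifts to horizontal lifts by the positive self-adjoint isometry from $q_\eps$ to $q_0$. It is smooth and $SO(2)$-equivariant. The composition $\Psi_\eps\circ\d f_x\circ\Phi_\eps^{-1}$ is the differential of the rotation taking $x$ to $f(x)$. Arguing as before, we find that $D_\eps$ agrees on invariant sections with the Levi-Civita connection of $k'_\eps$, transferred by $\Psi_\eps$. Likewise, $R_\eps$ is the transferred curvature of $k'_\eps$.
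\end{proof}

\begin{lem}\label{lem:hardy}
Suppose that $w+m\leq5$. Every $\Gamma_d$-invariant $v\in W^{m,p}(\R^4,V)$ with $\Pi v=0$ satisfies
\begin{equation*}
 \sum_{j=0}^m\norm{\rho^{j-m}\partial^jv}_{L^p}\leq C\norm{\partial^mv}_{L^p}.
\end{equation*}
\end{lem}
\begin{proof}
Consider the connected domain $\Omega=(0,1)^{4-d}\times\{1<\rho<2\}$. We claim that
\begin{equation*}
 \norm v_{W^{m,p}(\Omega)}\le C\norm{\partial^mv}_{L^p(\Omega)}
\end{equation*}
for all $\Gamma_d$-invariant $v$ on $\Omega$ with $\Pi v=0$. Otherwise, Rellich's theorem would produce a non-zero such $v$ with $\partial^mv=0$, which is a polynomial of degree less than $m$. These $V$-valued polynomials form a representation of weight $w+m-1\leq4$. Lemma~\ref{lem:invariants} then gives $v=\Pi v=0$, a contradiction.

Both conditions on $v$ are preserved by dilations and by translations in $y$. Up to a null set, $\R^4$ is tiled by translates of the domains $2^n\Omega$, $n\in\Z$. Rescaling the inequality to each tile and summing $p$-th powers proves the lemma.
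\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:operators}]
Part (i) follows from Lemma~\ref{lem:average}. For (ii), let $\mathcal D=\partial_\eps^lD_\eps$ with $l\geq0$, a differential operator on $M\setminus S$. By Taylor's formula, it suffices to prove that $\mathcal Du\in W^{m-1,p}$ and
\begin{equation}\label{eq:mainestimate}
 \norm{\mathcal Du}_{m-1,p}\le C_l\norm u_{m,p},
\end{equation}
uniformly for small $\eps$. This is clear away from $S$. We may therefore assume that $u$ is $\Gamma_d$-invariant and compactly supported in a model chart, and argue by induction on $d$. Lemma~\ref{lem:average} takes care of $\Pi u$, so it remains to treat $v=u-\Pi u$.

We first show that a $\Gamma_d$-invariant section $s$ supported in a shell $r/2\le\rho\le2r$, with $r\le1$, satisfies
\begin{equation}\label{eq:shell}
 \norm{\mathcal Ds}_{m-1,p}\le C\sum_{j=0}^mr^{j-m}\norm{\partial^js}_{L^p}.
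\end{equation}
For $d=2$, formula \eqref{eq:model2} shows that $\mathcal D=\sum_iA_i\partial_i+\rho^{-1}B$ in Cartesian coordinates, where $A_i$ and $B$ are smooth functions of $(\eps,y,\rho,\theta)$ up to $\rho=0$. Cartesian derivatives of order $j$ of such functions are $O(\rho^{-j})$, which gives \eqref{eq:shell}. For $d\geq3$, the operator $\mathcal D$ is invariant under translations in $y$ and homogeneous of degree $-1$ under dilations. It is therefore enough to consider $r=1$ in the model \eqref{eq:model34} on all of $\R^4$. By Lemma~\ref{lem:links}, that shell contains only singular points of smaller type. The induction hypothesis and an invariant partition of unity, periodic in $y$, give \eqref{eq:shell}.

Now choose a dyadic partition of unity $\chi_n(\rho)$ with $\abs{\partial^j\chi_n}\le C_j\rho^{-j}$. Applying \eqref{eq:shell} to $\chi_nv$ and then using Lemma~\ref{lem:hardy}, we obtain
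\begin{equation*}
 \sum_n\norm{\mathcal D(\chi_nv)}^p_{m-1,p}\le C\sum_{j=0}^m\norm{\rho^{j-m}\partial^jv}^p_{L^p}\le C\norm u^p_{m,p}.
\end{equation*}
The supports have bounded overlap, so $\sum_n\mathcal D(\chi_nv)$ converges in $W^{m-1,p}$. Its sum is $\mathcal Dv$ almost everywhere, and \eqref{eq:mainestimate} follows.
\end{proof}

\subsection{Existence theorem}

\begin{thm}\label{thm:existence}
Fix $p>4$. For small $\eps$ there are metrics $\gamma_\eps$ on $M$, forming a smooth curve in $W^{2,p}$ with $\gamma_0=g_0$, such that
\begin{equation*}
 g_\eps\coloneqq\gamma_\eps(\Phi_\eps\cdot,\Phi_\eps\cdot)
\end{equation*}
has the following properties.
\begin{numberedlist}
\item On $M\setminus S$, it is an anti-self-dual Einstein orbifold metric, analytic in harmonic coordinates, with
\begin{equation*}
 \scal(g_\eps)=\frac{4\pi}{5}\,\frac{\Area(S,g_0)}{\Vol(M,g_0)}\,\eps .
\end{equation*}
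\item It is bi-Lipschitz to $g_0$, so its completion is $M$ and its volume is finite.
\item In a uniformizing chart at a point $x$ of type $d$, it differs from the flat metric of $\R^{4-d}\times C^d_\eps$ by $O(\operatorname{dist}(x,\cdot))$. In particular, the cone angle of $M$ along $S$ is $2\pi(1+\eps)/5$.
\end{numberedlist}
\end{thm}

We first set up the equation. Let $E=\Lambda^+(k_0)$, and let $B_\eps$ be the Levi-Civita connection of $\Lambda^+(k_\eps)$, transferred to $E$ by $\Phi_\eps$. For an $E$-valued form $u$, the notation $u^\eps$ will now mean that $\Phi_\eps$ is inserted in its arguments. If $a$ is an $E$-valued one-form, the connection $B_\eps+a^\eps$ on $M\setminus S$ has curvature $F(\eps,a)^\eps$, where
\begin{equation*}
 F(\eps,a)=R^+_\eps+\Alt(D_\eps a)+\tfrac12[a\wedge a].
\end{equation*}
Here $R_\eps^+$ is the action of $R_\eps$ on $\Lambda^+$, and $\Alt$ is exterior multiplication of the two covector factors. The bundle $T^*M\otimes E$ has weight two and $W^{2,p}$ is an algebra. By Theorem~\ref{thm:operators}, $F$ is therefore a smooth function of $\eps$ and $a\in W^{3,p}$ with values in $W^{2,p}$.

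The positive self-adjoint isometry between $k_0$ and $g_0$ identifies $E$ with $\Lambda^+(g_0)$. This provides a smooth form $\omega$ adapted to $g_0$ and a smooth flat connection $B_0+a_0$. We denote the corresponding twisted exterior derivative by $\d$, so that $\d\omega=0$. Since $F(0,a_0)=0$, the map
\begin{equation*}
 \Sigma(\eps,b)\coloneqq\eps^{-1}F(\eps,a_0+\eps b)
\end{equation*}
extends smoothly to $\eps=0$, with
\begin{equation}\label{eq:Sigma0}
 \Sigma(0,b)=\sigma+\d b,\qquad \sigma\coloneqq\partial_\eps F(0,a_0)\in W^{2,p}.
\end{equation}
We will solve $Q(\Sigma(\eps,b))=0$. The next two lemmata provide the surjectivity of the linearization and a solution for $\eps=0$.

\begin{lem}\label{lem:hodge}
Every harmonic $E$-valued two-form on $(M,g_0)$ is a constant multiple of $\omega$. Moreover, the map $b\mapsto\d Q_\omega(\d b)$, from $W^{3,p}(T^*M\otimes E)$ to $W^{2,p}(S^2_0E\otimes\bigwedge^4T^*M)$, has a bounded right inverse.
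\end{lem}
\begin{proof}
As a flat bundle, $E=X\times_GP$. The harmonic forms are thus given by $(H^2(X,\R)\otimes P)^G$, which is one-dimensional by Proposition~\ref{prop:K3}.

For $\varphi\in W^{2,p}(S^2_0E)$, consider the self-dual form $\psi^a=\sum_b\varphi^{ab}\omega^b$. It is pointwise orthogonal to $\omega$, because $\varphi$ is trace-free. Green's operator therefore gives a self-dual $\xi\in W^{4,p}$ with $\psi=\Delta\xi=2(\d\d^*\xi)^+$. The map $\d Q_\omega$ annihilates anti-self-dual forms, and $\d Q_\omega(\psi)=4\varphi\vol_{g_0}$. Hence $b=\frac12\d^*\xi$ is a preimage of $\varphi\vol_{g_0}$.
\end{proof}

\begin{lem}\label{lem:residue}
There is $b_0\in W^{3,p}$ with $\sigma+\d b_0=c\,\omega$, where
\begin{equation*}
 c=-\frac{\pi}{15}\,\frac{\Area(S,g_0)}{\Vol(M,g_0)}\neq0 .
\end{equation*}
\end{lem}
\begin{proof}
On $M\setminus S$, put $\eta=\partial_\eps|_{\eps=0}(B_\eps+a_0^\eps)$. Since $F(0,a_0)=0$, differentiating the curvature gives $\sigma=\d\eta$ there. Thus $\d\sigma\in W^{1,p}$ vanishes almost everywhere, and $\sigma$ is closed on $M$. By Lemma~\ref{lem:hodge}, $\sigma+\d b_0=c\,\omega$ for some $b_0$ and $c$. Pairing with $\omega$ yields
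\begin{equation}\label{eq:pairing}
 6c\Vol(M,g_0)=\int_M\langle\sigma\wedge\omega\rangle .
\end{equation}

We compute this integral as a residue. Near a point of type $2$, take a positive orthonormal coframe for \eqref{eq:smoothmodel} with $e^1,e^2$ pulled back from the $y$-plane, $e^3=\d\rho$ and $e^4=\rho(\d\theta+\lambda\alpha)$. Let $(s_1,s_2,s_3)$ be the associated standard triple. Then $s_1$ is smooth across $S$, and $s_2+is_3=(e^1+ie^2)\wedge(e^3+ie^4)$ is $e^{-i\theta}$ times a smooth form. The connection form in this frame is therefore $\d\theta\otimes s_1$ plus a bounded, rotation-invariant term which is smooth in $\eps$. Pulling back by $\theta\mapsto\lambda\theta$ gives $B_\eps$. As $\partial_\eps a_0^\eps$ is bounded, we obtain
\begin{equation*}
 \eta=\d\theta\otimes s_1+O(1).
\end{equation*}

The isometry between $k_0$ and $g_0$ is positive and commutes with $\Gamma_2$. It therefore preserves $TS$ and its invariant complement, together with their orientations. Consequently, $\langle s_1,\omega\rangle$ restricts to the $g_0$-area form $\d A$ of $S$. Let $\chi$ be a test function whose support contains no points of type $3$ or $4$. We apply Stokes' theorem to $\chi\langle\eta\wedge\omega\rangle$ outside a shrinking tube around $S$. Since $\theta$ has period $2\pi/5$ in $M$, this gives
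\begin{equation}\label{eq:stokes}
 \int_M\chi\langle\sigma\wedge\omega\rangle+\frac{2\pi}{5}\int_S\chi\,\d A=-\int_M\d\chi\wedge\langle\eta\wedge\omega\rangle .
\end{equation}

In a model chart of type $d\geq3$, the form $\partial_\eps B_\eps$ is independent of $y$, and its coefficients are homogeneous of degree $-1$ in $z$. By induction on $d$, it is integrable on the unit shell. Hence the integral of $\abs\eta$ over $\{\rho<\delta\}$ is locally $O(\delta^{d-1})$. Cutting off at scale $\delta$ changes the right-hand side of \eqref{eq:stokes} by $O(\delta^{d-2})$, which tends to zero. So \eqref{eq:stokes} extends first across the points of type $3$, and then across those of type $4$. Taking $\chi=1$ and using \eqref{eq:pairing} determines $c$. It is non-zero because $S$ is non-empty by Lemma~\ref{lem:types}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:existence}]
By \eqref{eq:Sigma0} and Lemma~\ref{lem:residue}, the smooth map $(\eps,b)\mapsto Q(c^{-1}\Sigma(\eps,b))$ vanishes at $(0,b_0)$. By Lemma~\ref{lem:hodge}, its derivative in $b$ has a bounded right inverse there. The implicit function theorem yields a smooth curve $b_\eps$ in $W^{3,p}$ such that $\omega_\eps\coloneqq c^{-1}\Sigma(\eps,b_\eps)$ satisfies $Q(\omega_\eps)=0$ and $\omega_0=\omega$.

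Since $W^{2,p}\subset C^1$, for small $\eps$ the form $\omega_\eps$ is adapted to a metric $\gamma_\eps\in W^{2,p}$, which depends smoothly on $\eps$. On $M\setminus S$, the form $(\omega_\eps)^\eps$ is then adapted to $g_\eps$, and the connection $B_\eps+(a_0+\eps b_\eps)^\eps$ has curvature $c\eps\,(\omega_\eps)^\eps$. For $\eps\neq0$, Proposition~\ref{prop:connection} with $\kappa=c\eps$ proves (i). Part (ii) holds because $\Phi_\eps^{\pm1}$ is bounded.

For (iii), the value $\gamma_\eps(x)$ is $\Gamma_d$-invariant and lies in a representation of weight two. By Lemma~\ref{lem:invariants}, it is the orthogonal sum of an inner product on $\R^{4-d}$ and a multiple of the standard one on $\R^d$. As $\gamma_\eps$ is of class $C^1$, formulas \eqref{eq:model2} and \eqref{eq:model34} now show that $g_\eps$ has the asserted form after a linear change of $y$ and a rescaling of $\rho$.
\end{proof}

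\begin{rem}\leavevmode
\begin{numberedlist}
\item Apart from Lemma~\ref{lem:types}, the proof used only the first assertion of Lemma~\ref{lem:hodge}. It therefore applies to any compact, oriented, locally hyper-K\"ahler four-orbifold with $\dim H^2(M,\Lambda^+)=1$ for which $S$ is non-empty and consists of points of the three types above.
\item Pulling back to $X$, we obtain quaternionic K\"ahler cone metrics on a K3 orbifold with two isolated singular points. Their only cone angle is $2\pi(1+\eps)$, which is arbitrarily close to $2\pi$.
\end{numberedlist}
\end{rem}

\section{Application: Non-symmetric metrics on the four-sphere}
\label{sec:applications}

We now study the geometry of the metrics $g_\eps$, beginning with their curvature near the singular set. As in \cite{CST}, a curvature norm detects that they are not locally homogeneous.

\begin{prop}\label{prop:curvature}
Define $U_\eps$ by $(U_\eps)^\eps=\mathrm{Riem}(g_\eps)$. For small $\eps$ we have $U_\eps\in W^{1,p}(M)$, and $U_\eps\to U_0$ uniformly as $\eps\to0$. In particular, $g_\eps$ has bounded curvature. The norm of its Weyl tensor extends continuously to $M$, vanishes at the two points of type $4$, and is not identically zero.
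\end{prop}
\begin{proof}
By Theorem~\ref{thm:operators}, the tensors $D_\eps\gamma_\eps\in W^{1,p}$ and $D_\eps D_\eps\gamma_\eps\in L^p$ depend continuously on $\eps$. Expressing the curvature of $g_\eps$ through the connection and curvature of $k_\eps$, we see that $U_\eps\to U_0$ in $L^p$.

Let $L_\eps$ be the operator $\d^\nabla+(\d^\nabla)^*$ of $g_\eps$ on complexified $\bigwedge^2T^*M$-valued forms, transferred by $\Phi_\eps$. It acts on a bundle of weight two. It has the form $A_\eps D_\eps+A'_\eps$, where the coefficients are smooth functions of $\gamma_\eps$ and $D_\eps\gamma_\eps$ and so converge uniformly. By Theorem~\ref{thm:operators}, $L_\eps\to L_0$ as operators $W^{1,q}\to L^q$, both for $q=p$ and for the conjugate exponent $q=p'<2$. Since $L_0$ is elliptic and formally self-adjoint, $L_\eps\pm i$ is invertible for both exponents when $\eps$ is small.

The curvature tensor of an Einstein metric is closed and coclosed. In terms of the Hermitian $L^2$-pairing of $g_\eps$, we therefore have $(U_\eps,L_\eps\varphi)=0$ for all smooth $\varphi$ supported outside $S$. Let $U'\in W^{1,p}$ solve $(L_\eps+i)U'=iU_\eps$. Integration by parts gives
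\begin{equation*}
 \big(U'-U_\eps,(L_\eps-i)\varphi\big)=0
\end{equation*}
for the same $\varphi$. These sections are dense in $W^{1,p'}$, because $S$ has codimension two and $p'<2$. Hence $U_\eps=U'=i(L_\eps+i)^{-1}U_\eps$, and $U_\eps\to U_0$ in $W^{1,p}\subset C^0$.

At a point of type $4$, both $\gamma_\eps$ and $U_\eps$ are $SO(4)$-invariant by Lemma~\ref{lem:invariants}, so the Weyl tensor vanishes there. It does not vanish identically for small $\eps$, since $g_0$ is Ricci-flat but not flat.
\end{proof}

In fact, the metrics have no continuous symmetry at all.

\begin{prop}\label{prop:killing}
For small $\eps$, no connected open subset of the regular part of $(M,g_\eps)$ carries a non-zero Killing field.
\end{prop}
\begin{proof}
Local Killing fields of an analytic metric extend along all paths \cite{Nom60}. For $\eps=0$ it is thus enough to show that the Lie algebra $\mathfrak k$ of germs of Killing fields at the center $x$ of a chart of type $4$ is zero. The group $\Gamma_4$ acts on $\mathfrak k$, and acts irreducibly on the tangent space.

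If some element of $\mathfrak k$ is non-zero at $x$, then $g_0$ is locally homogeneous near $x$. Its curvature vanishes at $x$, so it is flat near $x$. Otherwise $\mathfrak k$ is a $\Gamma_4$-invariant subalgebra of $\mathfrak{so}(4)$. If it is non-zero, it contains one of the factors $\mathfrak{sp}(1)_\pm$. Together with $\Gamma_4$, that factor acts transitively on small distance spheres, with irreducible isotropy representation. The spheres are then round, so $g_0$ is conformally flat near $x$. Being Ricci-flat, it is again flat near $x$. In either case analyticity makes $g_0$ flat everywhere, contradicting Proposition~\ref{prop:K3}.

Suppose now that $g_{\eps_j}$ has a non-zero local Killing field $K_j$ for a sequence $\eps_j\to0$. Extend $K_j$ to the universal cover of the regular part, which is connected, and normalize $(K_j,\nabla K_j)$ to have length one at a base point. This pair is parallel for a connection built from the Christoffel symbols and the curvature of $g_{\eps_j}$. These converge locally uniformly, by Theorem~\ref{thm:existence} and Proposition~\ref{prop:curvature}. A subsequence therefore converges to a non-zero Killing field of $g_0$, which is impossible.
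\end{proof}

It remains to identify the underlying space.

\begin{prop}\label{prop:sphere}
$M$ is homeomorphic to $S^4$.
\end{prop}
\begin{proof}
We first show that all local groups are generated by plane rotations. This holds for $\Gamma_4$, so consider smooth points of $X$. An involution in $G$ acts non-trivially on $\Lambda^+$, and is therefore a plane rotation at each such fixed point.

Let $\tau\in G$ have order $n\in\{3,5\}$. It is holomorphic for the complex structure on its axis in $P$, and multiplies the holomorphic symplectic form by a primitive $n$-th root of unity $\zeta$. Its lift to the minimal resolution preserves every exceptional curve, so its invariant lattice has rank $r=16+2$. By \cite[Theorem~0.1]{AST11}, a non-symplectic automorphism of order $n\in\{3,5\}$ of a K3 surface has $((n-2)r-2)/(n-1)$ isolated fixed points. This gives $8$ for $n=3$ and $13$ for $n=5$.

We count those on an $E_8$-configuration. The central curve has three fixed points, so it is fixed pointwise. Moving outward along an arm, the eigenvalues at the far end of the $j$-th curve are $(\zeta^{-j},\zeta^{j+1})$. This fixed point is isolated precisely if $n\nmid j(j+1)$. The arms have lengths $1,2,4$, so each configuration contains $4$ isolated fixed points for $n=3$ and $6$ for $n=5$.

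On the smooth part of $X$, elements of order three therefore have no isolated fixed point. An element of order five has exactly one, which is then fixed by its dihedral normalizer. Thus a stabilizer of order five consists of plane rotations. All other subgroups of $G$ are generated by elements of order two and three, so the claim follows.

The quotient of $\R^4$ by a finite group generated by plane rotations is homeomorphic to $\R^4$ \cite{Lan16}, so $M$ is a closed topological manifold. The space $X$ is simply connected and $G$ has a fixed point, so $M$ is simply connected \cite{Arm68}. Finally, $H^2(M,\Q)=H^2(X,\Q)^G=0$. Hence $M$ is a homotopy sphere, and Freedman's theorem \cite{Fre82} applies.
\end{proof}

The plane rotations in the local groups have order $2$, $3$ or $5$, and the cone angles belonging to the first two orders have not been changed. Putting $\vartheta=2\pi(1+\eps)/5$ and combining Theorem~\ref{thm:existence} with the three propositions, we arrive at the result announced in the introduction.

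\begin{thm}\label{thm:final}
For every $\vartheta<2\pi/5$ sufficiently close to $2\pi/5$, there is a compact quaternionic K\"ahler cone-manifold of negative scalar curvature which is homeomorphic to $S^4$ and has cone angles $\pi$, $2\pi/3$ and $\vartheta$. It has finite volume and bounded curvature, and admits no non-zero local Killing field. In particular, it is not locally symmetric. For $\vartheta>2\pi/5$ sufficiently close to $2\pi/5$, the same holds with positive scalar curvature.\hfill\qedsymbol
\end{thm}

\end{document}
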